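\documentclass[12pt]{article}
\usepackage[UKenglish]{babel}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,fancybox,parskip}
\allowdisplaybreaks
\def\eb{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\ri{\mathrm{i}}
\def\Ree{\operatorname{Re}}
\def\Imm{\operatorname{Im}}
\def\DT{\partial_T}
\def\DX{\partial_X}
\def\loc{\mathrm{loc}}
\def\ul{\mathrm{ul}}
\def\ac{\mathrm{ac}}
\def\bP{\overline{\Psi}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
\textbf{\Large Validity of Whitham modulation theory for all time:}\\[2mm]
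\textbf{\Large the kinetic limit of the defocussing NLS equation}
\vspace{.8cm}

\setlength{\fboxsep}{10pt}
\doublebox{\parbox{12.5cm}{{\bf Abstract.}
We prove that, on the Whitham scale, every limit of solutions of the defocussing cubic Schr\"odinger equation with bounded local energy obeys one closed kinetic equation. This is the equation of generalised hydrodynamics, and it contains the Whitham equations with any number of phases. The result holds beyond wave breaking, needs no ansatz or statistical hypothesis, and allows an external potential which destroys integrability. The limit dynamics produces no entropy. Without a potential the limit is unique, so the semiclassical limit exists for all time for arbitrary WKB data of finite energy.}}
\end{center}

\section{Introduction}\label{sec-intro}

This paper concerns the limit $\eb\to0$ of the defocussing nonlinear Schr\"odinger (NLS) equation, written in the slow variables $T=\eb t$ and $X=\eb x$,
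\begin{equation}\label{nls}
\ri\eb\Psi_T+\tfrac12\eb^2\Psi_{XX}=\big(|\Psi|^2+V(T,X)\big)\Psi\,,\qquad X\in\R\,,\quad 0\le T\le T_0\,.
\end{equation}
The potential $V$ is real and $T_0$ is arbitrary. A modulated wavetrain $\Psi=\sqrt\rho\,e^{\ri\phi/\eb}$, with $u=\phi_X$, leads to the hyperbolic \emph{Whitham modulation equations} (WMEs)
\begin{equation}\label{swe}
\rho_T+(\rho u)_X=0\,,\qquad u_T+uu_X+\rho_X=-V_X\,.
\end{equation}
For $V=0$ these were justified by \textsc{Grenier}~\cite{gr} for decaying data. On a non-zero background they were justified by \textsc{D\"ull \& Schneider}~\cite{ds} in analytic spaces, and by \textsc{Bridges, Kostianko \& Zelik}~\cite{bkz} in Sobolev spaces for as long as the solution of \eqref{swe} is smooth. Such solutions usually break. Whitham theory predicts that new phases then appear, and that \eqref{swe} gives way to the multiphase WMEs of \cite{ffm,fl}. Our aim is a validity theory which does not stop at breaking.

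The number of phases is not known in advance, so we use an unknown which makes sense for every solution. For $z=\lambda+\ri\eta$ in the upper half plane $\C_+$, let $a(T,X,z)$ be the unique solution of
\begin{equation}\label{ric}
\eb a_X=\ri za+\Psi-\bP a^2\,,\qquad |a|\le1\ \text{ on }\R\,.
\end{equation}
This is a Weyl function of the Zakharov--Shabat operator. A family $\Psi=\Psi^\eb$ is said to have the \emph{spectral density} $f(T,X,\lambda)\ge0$ at time $T$ if, as $\eb\to0$,
\begin{equation}\label{f-def}
\bP a\rightharpoonup \ri\int_\R\frac{f(T,X,\mu)}{z-\mu}\,d\mu\quad\text{weakly in }L^2_\loc(dX)\,,\ \text{ for every }z\in\C_+\,.
\end{equation}
One may think of $f$ as a nonlinear Wigner distribution, with $\lambda$ as the velocity. We show that it satisfies
\begin{equation}\label{kin}
f_T+(vf)_X-V_Xf_\lambda=0\,,\qquad
v(\lambda)=\lambda+2\,\mathrm{p.v.}\!\int_\R\frac{v(\mu)-v(\lambda)}{(\mu-\lambda)^2}\,f(\mu)\,d\mu\,.
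\end{equation}
For each $n$, the $n$-phase WMEs are an exact reduction of \eqref{kin}.

Two bodies of earlier work are relevant. The first is the theory of \textsc{Lax \& Levermore}~\cite{ll}, which \textsc{Jin, Levermore \& McLaughlin}~\cite{jlm} extended to \eqref{nls} with $V=0$. It gives weak limits after breaking, for data of a restricted shape which are first replaced by reflectionless data. It rests on inverse scattering, which is not available for a general potential. For the Benjamin--Ono equation an explicit formula serves instead (see \cite{ggm}). Energy methods need no integrability, but they apply before breaking (see \cite{lwz} for a recent example).

The second is kinetic theory. \textsc{El}~\cite{el} obtained an equation of the type \eqref{kin} as a formal limit of the WMEs with infinitely many phases. \emph{Generalised hydrodynamics} \cite{cdy,bcdf,sp} arrives at such equations by assuming local equilibrium. Equation \eqref{kin} itself comes from that literature: see \cite{dbdm,be} for the NLS equation, \cite{dy} for the force term, and \cite{ddky} for solutions of zero entropy. The hydrodynamic limit has been proved for hard rods \cite{bds} and the box-ball system \cite{cs}. Effective velocities have been established for special soliton gases \cite{ggjmm} and for the Toda lattice in equilibrium \cite{ag}. We know of no published derivation for a nonlinear PDE with general data, with or without a force.

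Our proof uses the Weyl function identities of \textsc{Johnson \& Moser}~\cite{jm} and \textsc{Kotani}~\cite{ko}, the conservation law for the diagonal Green's function (compare \cite{hkv}), and the div-curl lemma \cite{ta}. The factorisation which that lemma provides is known in physics from \textsc{Zamolodchikov}~\cite{za}. The new point is that the determinant of two of the conserved currents is pointwise small near the real $z$-axis. This closes the averaged equations, and no information about the oscillations is needed.

The paper is arranged as follows. In \S\ref{sec-wmt} we give the weak form of \eqref{kin} and recover the WMEs from it. Conventions are fixed in \S\ref{sec-setup}, and the conservation laws are derived in \S\ref{sec-laws}. The three parts of the main theorem are proved in \S\ref{sec-closure}, \S\ref{sec-entropy} and \S\ref{sec-unique}, and its corollaries in \S\ref{sec-wkb}.

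Throughout, $V$ and $V_X$ are continuous, $V_{XX}$ is bounded, and $\Psi^\eb\in C([0,T_0];H^1_\loc(\R))$ are solutions of \eqref{nls} such that
\begin{equation}\label{energy}
\sup_{0<\eb\le1}\ \sup_{T\le T_0}\ \sup_{X_0\in\R}\ \int_{X_0}^{X_0+1}\big(\eb^2|\Psi^\eb_X|^2+|\Psi^\eb|^4\big)\,dX<\infty\,.
\end{equation}
The \emph{filling fraction} $\theta\in[0,1]$ in the statement is determined by $f$, see \eqref{theta}. For a multiphase wave it equals $1$ in the spectral gaps and $0$ in the bands.

\begin{theorem}\label{main}
Every sequence $\eb\to0$ has a subsequence along which $\Psi^\eb$ has a spectral density $f$ at every $T\in[0,T_0]$. For any such subsequence the following hold.
\begin{enumerate}
\item[(i)] The function $f$ is a weak solution of \eqref{kin} in the sense of Definition \ref{def-weak}. For every $T$, weakly in $L^1_\loc(\R)$,
\begin{equation}\label{moments}
|\Psi^\eb|^2\rightharpoonup\int f\,d\lambda\,,\qquad
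\eb\Imm\big(\overline{\Psi^\eb}\,\Psi^\eb_X\big)\rightharpoonup\int\lambda f\,d\lambda\,.
\end{equation}
\item[(ii)] No entropy is produced. That is, for every $B\in C^1[0,1]$,
\begin{equation}\label{renorm}
\DT\big(fB(\theta)\big)+\DX\big(vfB(\theta)\big)-V_X\partial_\lambda\big(fB(\theta)\big)=0
\end{equation}
in distributions, with initial value $fB(\theta)|_{T=0}$.
\item[(iii)] If $V=0$, a weak solution of \eqref{kin} is determined by its initial value. Hence, if the data $\Psi^\eb(0)$ have a spectral density, the whole family converges for every $T$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor-wkb}
Let $\Psi^\eb(0)=\sqrt{\rho_0}\,e^{\ri\phi_0/\eb}$, where $\rho_0\ge0$ is bounded and continuous and $\phi_0$ is locally absolutely continuous.
\begin{enumerate}
\item[(a)] If $V=0$, the mass and momentum densities converge weakly as $\eb\to0$ for every $T$. The limits are the moments \eqref{moments} of the unique weak solution of \eqref{kin} with initial value
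\begin{equation}\label{semicircle}
f(0,X,\lambda)=\tfrac1{2\pi}\big(4\rho_0(X)-(\lambda-\DX\phi_0(X))^2\big)_+^{1/2}\,.
\end{equation}
\item[(b)] For any $V$, every limit satisfies $\theta\in\{0,1\}$ almost everywhere. On any open set of $(T,X)$ where $f$ is an $n$-phase density with $C^1$ edges, the edges satisfy the forced $n$-phase WMEs \eqref{wme}.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor-multi}
Let $V=0$, and let $\lambda_1<\dots<\lambda_{2n}$ be a bounded $C^1$ solution of \eqref{wme} on $[0,T_0]\times\R$ with $\inf(\lambda_{j+1}-\lambda_j)>0$. If $\Psi^\eb$ has the corresponding $n$-phase spectral density at $T=0$, then it has it for all $T\le T_0$.
\end{corollary}

\begin{remark}
In the usual settings solutions are global, and \eqref{energy} follows for every $T_0$ from uniform bounds on the conserved mass and energy. This is so for periodic data with a smooth periodic $V(X)$. It is so for data of finite mass in a smooth trap $V(X)\ge0$ whose derivatives of order at least two are bounded \cite{ca}. It is also so for $V=0$ when $\int\eb^2|\Psi_X|^2+(|\Psi|^2-1)^2\,dX$ is bounded \cite{ge}. The last class contains the data of \cite{bkz}, after a rescaling and a Galilean boost. Vacuum is allowed.
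\end{remark}

\begin{remark}
For $V\neq0$ we do not prove uniqueness for \eqref{kin}, so in that case the theorem describes all limit points. We do not prove that the number of phases is finite, and we give no rate of convergence.
\end{remark}

\section{Whitham modulation theory in spectral variables}\label{sec-wmt}

A prime denotes $\partial_z$, and subscripts $T,X,\lambda,\eta$ denote partial derivatives. For $0\le f\in L^1\cap L^\infty(\R)$ put
\begin{equation}\label{w-def}
w(z)=z+2\int_\R\frac{f(\mu)}{\mu-z}\,d\mu\,,\qquad\gamma=\Imm w\,.
\end{equation}
Then $\gamma$ is harmonic, $\gamma\ge\eta$, and its boundary value is $2\pi f$. Call $f$ \emph{admissible} if $\gamma_\eta=\Ree w'\ge0$ in $\C_+$. In that case $\gamma_\eta$ has a boundary measure $\sigma$, the density of states. Its absolutely continuous part has density $\sigma_\ac=\lim_{\eta\to0}\gamma_\eta$. Almost everywhere on $\{f=0\}$ we have $\sigma_\ac=\lim\gamma/\eta\ge1$. Hence almost everywhere
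\begin{equation}\label{theta}
2\pi f+\sigma_\ac>0\,,\qquad\text{and we define}\quad\theta=\frac{2\pi f}{2\pi f+\sigma_\ac}\,.
\end{equation}

A \emph{flux} of an admissible $f$ is a holomorphic function $\Omega$ on $\C_+$ with two properties. First, $\Omega-\frac12z^2$ is bounded and tends to zero as $\eta\to\infty$. Second, $q=\Imm\Omega$ satisfies
\begin{equation}\label{closure}
W:=q\gamma_\eta-\gamma q_\eta\longrightarrow0\quad\text{in }L^1_\loc(d\lambda)\ \text{ as }\eta\to0\,.
\end{equation}
We write $2\pi J$ for the boundary value of $q$. If $f$ and $J=vf$ are smooth and decaying, then on the real axis $\gamma_\eta=1-2\pi|\partial_\lambda|f$ and $q_\eta=\lambda-2\pi|\partial_\lambda|J$. Where $f>0$, condition \eqref{closure} reads $q_\eta=v\gamma_\eta$, and this is the integral equation in \eqref{kin}. Thus \eqref{closure} is the weak form of that equation. It determines $J$ without any smoothness of $f$.

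\begin{lemma}\label{lem-flux}
An admissible $f$ has at most one flux.
\end{lemma}

\begin{proof}
Given two fluxes, put $U=(q_1-q_2)/\gamma$. Then $\nabla\cdot(\gamma^2\nabla U)=0$ in $\C_+$, and $\gamma^2U_\eta\to0$ in $L^1_\loc(d\lambda)$. Multiply by $\chi^2\arctan U$ with $\chi\in C_c^\infty(\C)$, integrate over $\eta>\eta_0$, apply the Cauchy--Schwarz inequality, and let $\eta_0\to0$. Since $(1+U^2)\arctan^2U\le\frac14\pi^2U^2$, we obtain
\[
\int_{\C_+}\chi^2\gamma^2\frac{|\nabla U|^2}{1+U^2}\le\pi^2\|q_1-q_2\|_{L^\infty}^2\int|\nabla\chi|^2\,.
\]
A logarithmic cut-off can equal one on any given disc and have arbitrarily small $\int|\nabla\chi|^2$. So $U$ is constant. The constant is zero because $q_1-q_2$ is bounded and $\gamma\ge\eta$. The normalisation at infinity then gives $\Omega_1=\Omega_2$.
\end{proof}

Below, $L^p_\ul$ is the uniformly local space in $X$, and $I$ is an arbitrary interval of length one.

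\begin{definition}\label{def-weak}
A function $f(T,X,\lambda)$ is a \emph{weak solution} of \eqref{kin} if the following hold.

(a) For every $T$, $f$ is admissible for almost every $X$. For almost every $(T,X)$ it has a flux $\Omega$, and \eqref{closure} also holds in $L^1_\loc([0,T_0]\times\R^2)$.

(b) For every $z$, $w$ is weakly continuous in $T$ with values in $L^2_\loc$, and in distributions
\begin{equation}\label{w-eq}
w_T+\Omega_X=V_X(w'-1)\,.
\end{equation}

(c) There is $h\in L^\infty(0,T_0;L^1_\ul)$, $h\ge1$, such that $|w-z|^2+|\Omega-\frac12z^2|^2\le h$ and, for $0<\eta\le1$ and $S\ge1$,
\begin{equation}\label{speed}
\big(|q-\lambda\gamma|-S\gamma\big)_+\le\frac h{S^2}\,,\qquad
\int_I\big(|q_\eta-\lambda\gamma_\eta|-S\gamma_\eta\big)_+d\lambda\le h\Big(\frac1{S^2}+\eta\log\frac2\eta\Big)\,.
\end{equation}
\end{definition}

Condition \eqref{speed} says that little mass moves much faster than $\lambda$. It forces $J=0$ where $f=0$, so that $J=vf$ with $v$ defined on $\{f>0\}$. The imaginary part of \eqref{w-eq} at $\eta=0$ is then the first equation of \eqref{kin}.

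\subsection{The multiphase WMEs}

Let $\lambda_1<\dots<\lambda_{2n}$. These are the \emph{edges}, the intervals $(\lambda_{2j-1},\lambda_{2j})$ are the \emph{gaps}, and the rest of $\R$ consists of \emph{bands}. Put $R=\prod_j(z-\lambda_j)$, with $\sqrt R\sim z^n$ at infinity. The quasimomentum and quasienergy of the $n$-phase waves of NLS are defined by
\[
w'=P/\sqrt R\,,\qquad\Omega'=Q/\sqrt R\,,\qquad w=z+O(z^{-1})\,,\qquad\Omega=\tfrac12z^2+O(z^{-1})\,.
\]
Here $P$ and $Q$ are the real polynomials of degrees $n$ and $n+1$ for which $w'$ and $\Omega'$ have integral zero over each gap \cite{ffm,fl}. The polynomial $P$ has one zero in each gap. It follows that $\gamma=0$ and $\gamma_\eta>0$ on the bands, while $\gamma>0$ and $\gamma_\eta=0$ on the gaps. So $f=\gamma(\lambda+\ri0)/2\pi$ is admissible. We call it the \emph{$n$-phase density}.

\begin{proposition}\label{prop-wme}
This $\Omega$ is the flux of the $n$-phase density. If the edges are $C^1$ functions of $(T,X)$, then \eqref{w-eq} is equivalent to
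\begin{equation}\label{wme}
\DT\lambda_j+\frac{Q(\lambda_j)}{P(\lambda_j)}\,\DX\lambda_j=-V_X\,,\qquad j=1,\dots,2n\,.
\end{equation}
A bounded $C^1$ solution of \eqref{wme} on $[0,T_0]\times\R$ with uniformly separated edges gives a weak solution of \eqref{kin}.
\end{proposition}

\begin{proof}
We have $\gamma=q=0$ on the bands and $\gamma_\eta=q_\eta=0$ on the gaps. Near an edge, $\gamma$ and $q$ are $O(|z-\lambda_j|^{1/2})$ and their gradients are $O(|z-\lambda_j|^{-1/2})$. So $W$ is locally bounded, and \eqref{closure} follows by dominated convergence.

The equivalence is the argument of \cite{ffm}. In $w'_T+\Omega'_X-V_Xw''$, the coefficient of $(z-\lambda_j)^{-3/2}$ vanishes exactly when \eqref{wme} holds. If all these coefficients vanish, the expression equals $P_1/\sqrt R$ for a real polynomial $P_1$ of degree less than $n$. Its period around each gap is zero, so $P_1$ has $n$ zeros and vanishes. Integration from $z=\infty$ gives \eqref{w-eq}.

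For the last claim, all bounds are uniform on compact sets of edges. The density $f$ has compact support and $|J|\le Cf$, so the Poisson formula gives $|q-\lambda\gamma|\le C\gamma$. On the bands $|Q/P-\lambda|\le C$, and the Poisson formula gives $|\Ree(\Omega'-zw')|\le C\gamma_\eta$. Thus $|q_\eta-\lambda\gamma_\eta|\le C\gamma_\eta+\eta|w'|$, and (c) holds with a constant $h$.
\end{proof}

For $n=1$ and $\lambda_{1,2}=u\mp2\sqrt\rho$ we have $w=u+\sqrt{(z-u)^2-4\rho}$. The speeds in \eqref{wme} are $u\mp\sqrt\rho$, and \eqref{wme} is the diagonal form of \eqref{swe}.

\section{Setup and plan of the proof}\label{sec-setup}

We usually omit the superscript $\eb$ on $\Psi$ and $a$. For fixed $\eb$, \eqref{energy} implies that $\Psi$ is bounded. Let $\mathcal M$ be the uncentred maximal operator in $X$ and put
\[
N=1+\mathcal M\Psi\,.
\]
By the Hardy--Littlewood theorem, $N$ is bounded in $L^\infty(0,T_0;L^4_\ul)$ uniformly in $\eb$.

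The weak limit of a quantity $F$ as $\eb\to0$, as a function of $(T,X)$, is written $\av F$. Every quantity to which we apply this is bounded in $L^p_\loc$ for some $p>1$, together with its $z$-gradient, locally uniformly in $z\in\C_+$. So along one subsequence the limits exist for all $z$. For almost every $(T,X)$ they are continuous in $z$, and holomorphic or harmonic if $F$ is.

Let $h_0\in L^\infty(0,T_0;L^1_\ul)$ be the density of the absolutely continuous part of the limit of the measures $(N^4+\eb^2|\Psi_X|^2)\,dXdT$. If $|F|^r\le N^4+\eb^2|\Psi_X|^2$ with $r=1$ or $2$, then $|\av F|^r\le h_0$ by lower semicontinuity. We will take $h=Ch_0$ in Definition \ref{def-weak}.

A pair $(F,\Phi)$, depending on $\eb$, is called a \emph{current} if it is bounded in $L^2_\loc$ and $F_T+\Phi_X$ is precompact in $H^{-1}_\loc((0,T_0)\times\R)$. The div-curl lemma of Murat and Tartar \cite{ta} states that two weakly convergent currents satisfy
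\begin{equation}\label{divcurl}
\Phi_1F_2-F_1\Phi_2\ \longrightarrow\ \av{\Phi_1}\av{F_2}-\av{F_1}\av{\Phi_2}\quad\text{in distributions.}
\end{equation}

The plan is to construct currents whose weak limits are $(w,\Omega)$, $(\gamma,q)$ and $(w',\Omega')$. The first gives \eqref{w-eq}. By \eqref{divcurl}, the other two express $W$ as the weak limit of an algebraic expression, which we estimate pointwise.

\section{Weyl functions and approximate conservation laws}\label{sec-laws}

Put
\[
k=\eta\,\frac{1+|a|^2}{1-|a|^2}\,,\qquad
\mathcal L=\eb\DX-\ri z+2\bP a\,.
\]

\begin{lemma}\label{lem-weyl}
For bounded continuous $\Psi$, problem \eqref{ric} has a unique solution. It is holomorphic in $z$, and
\begin{equation}\label{a-bounds}
1-|a|^2\ge\frac\eta{\eta+\mathcal M\Psi}\,,\qquad|a|\le\frac{\mathcal M\Psi}\eta\,.
\end{equation}
If $\mathcal Lr=\ri\varphi a$, where $\varphi$ is Lipschitz and $r$ grows at most polynomially, then
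\begin{equation}\label{r-bound}
|r-\varphi a'|\le\eb\,\|\varphi_X\|_{L^\infty}\frac{1-|a|^2}{2\eta^2}\,;\qquad\text{moreover}\quad|a'|\le\frac{1-|a|^2}{2\eta}\,.
\end{equation}
\end{lemma}

\begin{proof}
From the equation,
\begin{equation}\label{kotani}
\eb\DX(1-|a|^2)=2\eta|a|^2-2\Ree(\bP a)(1-|a|^2)\,.
\end{equation}
So the unit disc is forward invariant. Solving from $a(-L)=0$ and letting $L\to\infty$ gives, by Montel's theorem, a solution which is holomorphic in $z$. The right side of \eqref{kotani} is at least $2\eta-2(\eta+|\Psi|)(1-|a|^2)$, and also $\eb|a|_X\le-\eta|a|+|\Psi|$. Integrating these inequalities from $-\infty$ gives \eqref{a-bounds}.

By \eqref{kotani}, the kernel $\mathcal K(X,Y)=\exp\big(\eb^{-1}\int_Y^X(\ri z-2\bP a)\big)$, $Y\le X$, satisfies
\begin{equation}\label{kernel}
|\mathcal K(X,Y)|=\frac{1-|a(X)|^2}{1-|a(Y)|^2}\,e^{-s}\,,\qquad s=\frac1\eb\int_Y^Xk\ \ge\ \frac\eta\eb(X-Y)\,.
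\end{equation}
In particular it decays exponentially. Solutions $a_1,a_2$ belonging to $\Psi_1,\Psi_2$ satisfy
\[
\eb(a_1-a_2)_X=(\ri z-\bP_1a_1-\bP_2a_2)(a_1-a_2)+(\Psi_1-\Psi_2)-(\bP_1-\bP_2)a_1a_2\,,
\]
and the kernel of this equation has modulus $|\mathcal K_1\mathcal K_2|^{1/2}$. This proves uniqueness. It also shows that $a$ is continuous under bounded, locally uniform convergence of $\Psi$. Likewise $a$ is differentiable in a parameter when $\Psi$ has a continuous derivative of polynomial growth.

Finally $\mathcal La'=\ri a$. Hence $a'=\ri\eb^{-1}\int_{-\infty}^X\mathcal Ka\,dY$ and $r=\ri\eb^{-1}\int_{-\infty}^X\mathcal K\varphi a\,dY$. By \eqref{kernel},
\[
\eb^{-1}|\mathcal K(X,Y)a(Y)|\,dY\le(2\eta)^{-1}(1-|a(X)|^2)\,e^{-s}\,|ds|\,.
\]
Since $X-Y\le\eb s/\eta$, this gives \eqref{r-bound}.
\end{proof}

The time part of the Zakharov--Shabat pair has the entries
\[
\alpha=-\tfrac\ri2\big(\tfrac12z^2+|\Psi|^2+V\big)\,,\qquad
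\beta=\tfrac12(\ri\eb\Psi_X-z\Psi)\,,\qquad
\beta^*=-\tfrac12(\ri\eb\bP_X+z\bP)\,.
\]
Define
\[
w^\eb=z+2\ri\bP a\,,\qquad
\Omega^\eb=-2\ri(\beta^*a-\alpha)-V=\tfrac12z^2+|\Psi|^2-\eb\bP_Xa+\ri z\bP a\,.
\]

\begin{lemma}\label{lem-time}
Let $r$ be the solution of $\mathcal Lr=\ri V_Xa$ of polynomial growth. Then
\begin{equation}\label{time}
\eb a_T=2\alpha a+\beta-\beta^*a^2+\eb r\,,\qquad w^\eb_T+\Omega^\eb_X=2\ri\bP r\,.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{nls} and the definitions give
\begin{gather*}
\eb\Psi_T=\eb\beta_X-\ri z\beta+2\alpha\Psi\,,\qquad
\eb\bP_T=\eb\beta^*_X+\ri z\beta^*-2\alpha\bP\,,\\
\eb\alpha_X+\bP\beta-\Psi\beta^*=-\tfrac\ri2\eb V_X\,.
\end{gather*}
Together with \eqref{ric} these yield
\[
\mathcal L(2\alpha a+\beta-\beta^*a^2)=\eb\Psi_T-\eb\bP_Ta^2-\ri\eb V_Xa=\mathcal L(\eb a_T-\eb r)\,.
\]
The operator $\mathcal L$ is injective on functions of polynomial growth, so the first identity follows. The same relations then give $\eb(\bP a)_T=\eb(\beta^*a+\frac\ri2|\Psi|^2)_X+\eb\bP r$, which is the second.

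To justify this for $H^1_\loc$ solutions, fix $\eb$ and mollify $\Psi$ in $X$. The mollified function is $C^1$ in $T$. It solves \eqref{nls} with an error of polynomial growth which tends to zero locally uniformly. By \eqref{kernel} the resulting errors in \eqref{time} tend to zero.
\end{proof}

The second Weyl function $b$ is the solution of $\eb b_X=-\ri zb+\bP-\Psi b^2$ with $|b|\le1$. The symmetry $\Psi(T,X)\mapsto-\bP(-T,-X)$, $V\mapsto V(-T,-X)$ of \eqref{nls} exchanges $a$ and $b$. So $b$ obeys the same bounds, and
\begin{equation}\label{b-time}
\eb b_T=-2\alpha b+\beta^*-\beta b^2+\eb\tilde r\,.
\end{equation}
By \eqref{r-bound} and Cauchy's estimate, $r/(1-|a|^2)$, $r'$ and $\tilde r$ are locally bounded in $(T,X,z)$, uniformly in $\eb$. Put
\begin{gather*}
g_0=\frac{1+ab}{1-ab}\,,\qquad g_+=\frac{2a}{1-ab}\,,\qquad g_-=\frac{2b}{1-ab}\,,\qquad g=\frac1{|1-ab|}\,,\\
\Gamma=zg_0+\tfrac\ri2(\bP g_+-\Psi g_-)\,,\qquad
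\hat a=\frac{2a}{1+|a|^2}\,,\qquad v_a=\lambda-\Imm(\bP\hat a)\,.
\end{gather*}
By \eqref{a-bounds} we have $k\le2(\eta+\mathcal M\Psi)$, and $|g_0|,|g_\pm|\le2g\le4(1+\mathcal M\Psi/\eta)$.

\begin{proposition}\label{prop-currents}
For each $z\in\C_+$ the pairs $(w^\eb,\Omega^\eb)$, $(k,kv_a)$ and $(g_0,\Gamma)$ are currents. If the first has the weak limit $(w,\Omega)$ for every $z$, then the other two have the weak limits $(\Imm w,\Imm\Omega)$ and $(w',\Omega')$.
\end{proposition}

\begin{proof}
The bounds in $L^2_\loc$ follow from those on $N$ and $\eb\Psi_X$. By \eqref{time}, the first pair and its $z$-derivative are currents.

Let $\mathcal D$ be $\eb\DX$ or $\eb\DT$. Suppose that $\mathcal Da=2c_0a+c_1-c_2a^2$ and $\mathcal Db=-2c_0b+c_2-c_1b^2$, with coefficients polynomial in $z$. Then $\mathcal D(1-ab)=-(c_1b+c_2a)(1-ab)$, and direct differentiation gives
\begin{align*}
2\Ree(c_2a-c_0)+\mathcal D\log(1-|a|^2)&=\frac{2\Ree\big((c_2-\bar c_1)a\big)-2(1+|a|^2)\Ree c_0}{1-|a|^2}\,,\\
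(c_2a-c_0)'-\mathcal D\Big(\frac{a'b}{1-ab}\Big)&=\frac{c_2'a-c_1'b-c_0'(1+ab)}{1-ab}\,.
\end{align*}
For $\eb\DX$ the coefficients are $(\frac\ri2z,\Psi,\bP)$. For $\eb\DT$ they are $(\alpha,\beta,\beta^*)$, up to the remainders in \eqref{time} and \eqref{b-time}. With $Z_1=\log(1-|a|^2)$ and $Z_2=-2\ri a'b/(1-ab)$ we obtain
\begin{equation}\label{exact}
\begin{aligned}
k&=\Imm w^\eb+\eb\DX Z_1\,,&\qquad kv_a&=\Imm\Omega^\eb-\eb\DT Z_1+O(\eb)\,,\\
g_0&=(w^\eb)'+\eb\DX Z_2\,,&\qquad\Gamma&=(\Omega^\eb)'-\eb\DT Z_2+O(\eb N^2)\,,
\end{aligned}
\end{equation}
locally uniformly in $(T,X,z)$. The functions $Z_j$ are bounded in $L^2_\loc$. So their contributions tend to zero in distributions, and they cancel in the space-time divergence. The remainders tend to zero in $L^2_\loc$.
\end{proof}

Since $\Ree g_0>0$, there are better bounds on average in $\lambda$. For $0<\eta\le1$,
\begin{equation}\label{cara}
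\int_I\Ree g_0\,d\lambda\le CN\,,\qquad\int_Ig\,d\lambda\le CN\log\frac2\eta\,.
\end{equation}
Indeed, by the Poisson formula the first integral is at most $C\Ree g_0(\lambda_0+\ri(\eta+1))$ for $\lambda_0\in I$. For the second, use $g=\frac12|1+g_0|$ and integrate the Schwarz--Pick inequality $|g_0'|\le\Ree g_0/\eta$ downwards from height one.

\section{Closure of the averaged equations}\label{sec-closure}

\subsection{The spectral density and its moments}

We have $|w^\eb-z|\le2|\Psi|$, and $w^\eb_T$ is bounded in $L^\infty(0,T_0;H^{-1}_\loc)$ by \eqref{time}. By the Arzel\`a--Ascoli theorem, along a subsequence $w^\eb(T)\rightharpoonup w(T)$ for all $T$ and $z$, and $w$ is weakly continuous in $T$. The left column of \eqref{exact} holds at each fixed time. Since $k\ge\eta$ and $\Ree g_0>0$, it gives $\Imm w\ge\eta$ and $\Ree w'\ge0$. For almost every $X$, the function $w-z$ is bounded, and it is $O(1/\eta)$ by \eqref{a-bounds}. The Herglotz representation now gives \eqref{w-def} with an admissible $f$, which is \eqref{f-def}.

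Equation \eqref{ric} gives
\begin{equation}\label{parts}
\ri z\bP a=-|\Psi|^2-\eb\bP_Xa+\bP^2a^2+\eb(\bP a)_X\,.
\end{equation}
Take $z=\ri\eta$. The function $d=\eta a-\Psi$ solves $\eb d_X+\eta d=-\eb\Psi_X-\eta\bP a^2$, and $\eta|\Psi||a|^2\le N^2$. Hence $\|d\|_{L^2_\ul}\le C/\eta$. Let $\rho$ and $p$ be any weak limit points of the left sides of \eqref{moments} at time $T$. Inserting $a=(\Psi+d)/\eta$ in the term $\eb\bP_Xa$ of \eqref{parts}, we find
\[
\int\frac{\eta f(\mu)}{\eta+\ri\mu}\,d\mu=\rho-\frac{\ri p}\eta+O(\eta^{-2})\quad\text{in }L^1_\loc(dX)\,,\ \text{ as }\eta\to\infty\,.
\]
The real part gives $\int f=\rho$ and $\int\mu^2f\in L^1_\loc$. The imaginary part then gives $\int\mu f=p$. This proves \eqref{moments}.

Pass to a further subsequence as in \S\ref{sec-setup}, and set $\Omega=\av{\Omega^\eb}$ and $q=\Imm\Omega$. By \eqref{parts},
\[
\Omega-\tfrac12z^2=\av{-2\eb\bP_Xa+\bP^2a^2}\,.
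\]
So $|w-z|^2+|\Omega-\frac12z^2|^2\le Ch_0$, and $\Omega-\frac12z^2\to0$ as $\eta\to\infty$. By \eqref{r-bound}, $2\ri\bP r=V_X((w^\eb)'-1)+O(\eb N)$. Therefore \eqref{time} yields \eqref{w-eq}.

\subsection{The determinant estimate}

Put $e_0=\Ree g_0$ and $e_+=\frac12(g_++\overline{g_-})$. Then
\begin{equation}\label{reGamma}
\Ree\Gamma=\lambda e_0-\Imm(\bP e_+)-\eta\Imm g_0\,.
\end{equation}
With $\hat b=2\bar b/(1+|b|^2)$, putting the terms over the denominator $|1-ab|^2$ gives
\begin{equation}\label{convex}
e_0=p_a+p_b\,,\qquad e_+=p_a\hat a+p_b\hat b\,,
\end{equation}
where
\[
p_a=\tfrac12g^2(1+|a|^2)(1-|b|^2)\,,\qquad p_b=\tfrac12g^2(1-|a|^2)(1+|b|^2)\,.
\]
In particular $|e_+|\le e_0$.

\begin{proposition}\label{prop-key}
For almost every $(T,X)$ and all $0<\eta\le1$,
\begin{equation}\label{key}
|W|\le8\eta\av{Ng}\,,\qquad\int_I|W|\,d\lambda\le Ch_0\,\eta\log\frac2\eta\,.
\end{equation}
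\end{proposition}

\begin{proof}
By Proposition \ref{prop-currents} and \eqref{divcurl}, $W=\av{k(v_ae_0-\Ree\Gamma)}$. By \eqref{reGamma} and \eqref{convex},
\[
v_ae_0-\Ree\Gamma=\eta\Imm g_0+p_b\Imm\big(\bP(\hat b-\hat a)\big)\,.
\]
The weight $p_a$ has cancelled. The remaining weight contains the factor $1-|a|^2$, so $kp_b\le2\eta g^2$. The map $a\mapsto\hat a$ is $2$-Lipschitz, whence
\[
|\hat b-\hat a|\le2|a-\bar b|\le2|1-ab|=2/g\,.
\]
As $k\le2N$, we get $|k(v_ae_0-\Ree\Gamma)|\le4\eta Ng+4\eta|\Psi|g$. This is the first bound. The second follows from \eqref{cara}.
\end{proof}

Thus $\Omega$ is the flux of $f$, and Definition \ref{def-weak}(a) holds. Finally, $|v_a-\lambda|\le N$ and \eqref{reGamma} give, for $\eta\le1$,
\[
|q-\lambda\gamma|-S\gamma\le2\av{N(N-S)_+}\,,\qquad
|q_\eta-\lambda\gamma_\eta|-S\gamma_\eta\le\av{(N-S)_+e_0+2\eta g}\,.
\]
Since $N(N-S)_+\le N^4/S^2$, these and \eqref{cara} give \eqref{speed}. Theorem \ref{main}(i) is proved.

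\section{Conservation of entropy}\label{sec-entropy}

Part (ii) is a renormalisation property in the sense of \textsc{DiPerna \& Lions}~\cite{dl}. Their theory does not apply, since $v$ has no known regularity in $X$. We regularise in $X$ with respect to a conserved mass, and use an anisotropic limit in the spirit of \textsc{Ambrosio}~\cite{am}. This requires a version of \eqref{key} without the logarithm.

\subsection{A sharper determinant estimate}

Let $K^\eta(\lambda)=(\pi\eta)^{-1}\operatorname{sech}(\lambda/\eta)$, and define
\[
\sigma^\eta=\lim_{\tau\to0}K^\eta*\Ree w'(\cdot+\ri\tau)=K^\eta*\sigma\,,\qquad
\ell^\eta=\lim_{\tau\to0}K^\eta*\Ree\Omega'(\cdot+\ri\tau)\,.
\]
The limits exist, because the derivative can be moved onto $K^\eta$ and $w-z$, $\Omega-\frac12z^2$ are bounded in $z$. For fixed $\eta$, they and their $\lambda$-derivatives are $O(\sqrt h)$, locally in $\lambda$.

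\begin{proposition}\label{prop-sharp}
For $0<\eta\le1$, the function $\mathcal W=q(\lambda+\ri\eta)\,\sigma^\eta(\lambda)-\gamma(\lambda+\ri\eta)\,\ell^\eta(\lambda)$ satisfies $\int_I|\mathcal W|\,d\lambda\le Ch_0\eta$.
\end{proposition}

\begin{proof}
Let $\zeta=\nu+\ri\tau$ with $0<\tau\le\eta$, and put
\[
\Xi(z,\zeta)=q(z)\Ree w'(\zeta)-\gamma(z)\Ree\Omega'(\zeta)\,.
\]
In this proof $g_0,g_\pm$ are evaluated at $z$, and $e_0,e_+$ at $\zeta$. By \eqref{divcurl},
\[
|\nabla_z\Xi|=\big|\av{\Gamma(z)e_0-g_0\Ree\Gamma(\zeta)}\big|\,.
\]
The Riccati equations give
\begin{gather*}
\eb\DX g_+=\ri zg_++2\Psi g_0\,,\qquad\eb\DX g_-=-\ri zg_-+2\bP g_0\,,\\
\eb\DX e_+=\ri\nu e_++2\Psi e_0+O(\tau g(\zeta))\,.
\end{gather*}
From these and \eqref{reGamma} we obtain an identity similar to the bilinear virial identities of \cite{pv}:
\begin{multline*}
\Gamma(z)e_0-g_0\Ree\Gamma(\zeta)=(z-\nu)\big(g_0e_0+\tfrac14g_+\overline{e_+}+\tfrac14g_-e_+\big)\\
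+\tfrac\ri4\eb\DX\big(g_+\overline{e_+}-g_-e_+\big)+O\big(\tau g(z)g(\zeta)\big)\,.
\end{multline*}
The exact derivative tends to zero in distributions. Put $\pi_1=\av{Ne_0}$ and $\pi_2=\av{Ng(\zeta)}$. Since $g(z)\le2N/\eta$ and $|e_+|\le e_0$,
\[
|\nabla_z\Xi|\le C\eta^{-1}\big(|z-\nu|\,\pi_1+\tau\pi_2\big)\,.
\]
By \eqref{key}, $|\Xi(\zeta,\zeta)|\le8\tau\pi_2$. Integrate vertically from $\zeta$ to $\nu+\ri\eta$, and then horizontally to $z$. This gives
\[
|\Xi(z,\zeta)|\le C\Big(1+\frac{(\lambda-\nu)^2}{\eta^2}\Big)\Big(\eta\,\pi_1+\tau\log\frac2\tau\ \pi_2\Big)\,.
\]
Multiply by $K^\eta(\lambda-\nu)$ and integrate over $\nu\in\R$ and $\lambda\in I$. By \eqref{cara} the result is at most $Ch_0(\eta+\tau\log^2(2/\tau))$. Let $\tau\to0$ and apply Fatou's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}(ii)}

Fix $\eta\le1$ and evaluate $\gamma,q$ at $\lambda+\ri\eta$. Put
\[
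D=\DT-V_X\partial_\lambda\,,\qquad m=\gamma+\sigma^\eta\,,\qquad M=q+\ell^\eta\,.
\]
By \eqref{w-eq},
\begin{equation}\label{two}
D\gamma+q_X=0\,,\qquad Dm+M_X=0\,,\qquad mq-M\gamma=\mathcal W\,.
\end{equation}
Let $\varphi\in C_c^1([0,T_0)\times\R^2)$ be supported in $X_-+1\le X\le X_+$, $|\lambda|\le\Lambda$. Choose $X_-$ to be a Lebesgue point of $\int_0^{T_0}h\,dT$. Fix $\kappa\ge1$, put $s=\kappa\eta$, and define a regularised filling fraction $\vartheta$ by
\begin{equation}\label{vartheta}
s\vartheta_X=\gamma-m\vartheta\,,\qquad\vartheta|_{X=X_-}=0\,.
\end{equation}
Then $0\le\vartheta\le1$ for $X\ge X_-$, and
\begin{equation}\label{varthetal}
s\DX\vartheta_\lambda=-m\vartheta_\lambda+(1-\vartheta)\gamma_\lambda-\vartheta\sigma^\eta_\lambda\,.
\end{equation}
We have $\eta|\gamma_\lambda|\le\gamma$ by Harnack's inequality, and $\eta|\sigma^\eta_\lambda|\le\sigma^\eta$ by the choice of $K^\eta$. Hence $\eta|\vartheta_\lambda|\le1$.

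\emph{Step 1: the defect.} Put $E=sD\vartheta+q-M\vartheta$. Using \eqref{two}, \eqref{vartheta} and $\DX D=D\DX-V_{XX}\partial_\lambda$, we compute
\begin{gather*}
sE_X=-mE+\mathcal W-s^2V_{XX}\vartheta_\lambda\,,\qquad E|_{X=X_-}=q|_{X=X_-}\,,\\
D\big(\gamma B(\vartheta)\big)+\big(qB(\vartheta)\big)_X=\frac{\gamma E-\vartheta\mathcal W}s\,\frac{dB}{d\vartheta}\,.
\end{gather*}
The first line gives
\[
\frac1s\int_{X_-+1}^{X_+}m|E|\,dX\le|q(X_-)|\,\mathcal E+\int_{X_-}^{X_+}\Big(\frac{|\mathcal W|}s+Cs|\vartheta_\lambda|\Big)dX\,,
\]
where $\mathcal E(T,\lambda)=\exp\big(-s^{-1}\int_{X_-}^{X_-+1}m\,dX\big)$. Test the second line with $\varphi$, and use $\gamma\le m$ and Proposition \ref{prop-sharp}. The result is
\begin{multline}\label{defect}
\Big|\iiint B(\vartheta)\,(\gamma D\varphi+q\varphi_X)+\iint\gamma B(\vartheta)\varphi\big|_{T=0}\Big|\\
\le\frac C\kappa+C\kappa\iiint\eta|\vartheta_\lambda|+C\|\mathcal E\|_{L^2(dTd\lambda)}\,.
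\end{multline}
The integrals are over $[0,T_0]\times[X_-,X_+]\times[-\Lambda,\Lambda]$ or its faces, and $C$ does not depend on $\eta$ or $\kappa$.

To justify the computation, first mollify $\gamma,m,q,M$ in $X$, with $\eta$ fixed. Then $\gamma$ and $m$ are Lipschitz in $T$. The two conservation laws in \eqref{two} acquire commutator terms which tend to zero in $L^2_\loc$, and $mq-M\gamma$ converges in $L^1_\loc$. By the choice of $X_-$, the trace $q(X_-)$ stays bounded in $L^2(dTd\lambda)$. So \eqref{defect} survives when the mollification is removed.

\emph{Step 2: the limit $\eta\to0$ with $\kappa$ fixed.} Almost everywhere $m\to m_0:=2\pi f+\sigma_\ac$, which is positive by \eqref{theta}. By Fatou's lemma $\mathcal E\to0$ almost everywhere, and hence in $L^2$.

We claim that, for each $T$, $\vartheta\to\theta$ and $\eta\vartheta_\lambda\to0$ in measure in $(X,\lambda)$. The functions $\gamma$, $K^\eta*\sigma_\ac$, $\eta\gamma_\lambda$ and $\eta K^\eta_\lambda*\sigma_\ac$ converge in $L^1_\loc(dXd\lambda)$ to $2\pi f$, $\sigma_\ac$, $0$ and $0$. Now consider the singular part of the measure $\sigma(X,d\lambda)\,dX$. Convolve it with $K^\eta$ in $\lambda$, and average over a window of length $L\eta$ in $X$. For each fixed $L$ the result tends to zero almost everywhere, by the differentiation theorem for measures. Also $\eta|K^\eta_\lambda|\le K^\eta$. Using continuity of translations in $L^1$, we conclude that every sequence $\eta\to0$ has a subsequence along which, for almost every $(X,\lambda)$,
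\[
(\gamma,\,m,\,\eta\gamma_\lambda,\,\eta\sigma^\eta_\lambda)(X+\eta y,\lambda)\longrightarrow(2\pi f,\,m_0,\,0,\,0)(X,\lambda)\quad\text{in }L^1_\loc(dy)\,.
\]
In the variable $y$ we have $s\DX=\kappa\partial_y$. Integrate \eqref{vartheta} and \eqref{varthetal} over $-L\le y\le0$. At the point $(X,\lambda)$ this gives
\[
\limsup\big(|\vartheta-\theta|+\eta|\vartheta_\lambda|\big)\le2e^{-m_0L/\kappa}\,.
\]
Since $L$ is arbitrary, the claim follows.

Finally, $\gamma\to2\pi f$ and $q\to2\pi J$ with domination. So we may let $\eta\to0$ in \eqref{defect}. The left side becomes $2\pi$ times the modulus of the weak form of \eqref{renorm}, and the right side becomes $C/\kappa$. Letting $\kappa\to\infty$ completes the proof. \qed

\section{Uniqueness without a potential}\label{sec-unique}

Let $V=0$. For a weak solution define $G(T,X,z)$ by
\[
G_X=\gamma\,,\qquad G_T=-q\,,\qquad G(0,0,z)=0\,,\qquad\text{and put}\quad Y=G_\eta\,.
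\]
Both $G$ and $Y$ are harmonic in $z$ and nondecreasing in $X$. For fixed $z$, their derivatives in $T$ and $X$ lie in $L^\infty(0,T_0;L^2_\loc)$, so they are continuous. The Jacobian of $(T,X)\mapsto(G,Y)$ is $\pm W$. Thus \eqref{closure} says that the monotone curve $X\mapsto(G,Y)$ does not move when $\eta=0$. For smooth solutions, with regular interaction kernels, this is the height function method of \textsc{H\"ubner \& Doyon}~\cite{hd}. It is also close to the variational principle of \cite{ll}.

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Take two weak solutions with the same initial value, and a common $h$. Write $G_0,Y_0$ for the common initial values of $G^j,Y^j$, $j=1,2$. Fix $T_*\le T_0$ and $\Lambda\ge1$, and let $|\lambda|\le\Lambda$ and $\eta\le1$. For $S\ge2\Lambda$ a power of two, consider the triangle
\[
\Delta=\{0\le T\le T_*\,,\ |X-X_*|\le S(T_*-T)\}\,.
\]
Let $H_S$ be the integral of $h\,dT$ along its two lateral sides. As a function of $X_*$, it is bounded in $L^1_\ul$ uniformly in $S$. So $H_S/S^2\to0$ for almost every $X_*$. Fix such an $X_*$. We may also assume that $\int h(T,X_*)\,dT<\infty$, and that $G^j,Y^j$ are the integrals of their derivatives along these sides and along $X=X_*$.

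\emph{Step 1: the apex lies near the initial curve.} Let $\delta_1$ and $\delta_2$ be the integrals, in $dT$ along the lateral sides, of
\[
\sum_j\big(|q^j|-S\gamma^j\big)_+\qquad\text{and}\qquad\sum_j\big(|q^j_\eta|-S\gamma^j_\eta\big)_+\,.
\]
Put $\mathcal A=\iint_\Delta(|W^1|+|W^2|)$. By \eqref{speed},
\begin{equation}\label{lateral}
\delta_1\le CH_SS^{-2}\,,\qquad\int_{-\Lambda}^\Lambda\delta_2\,d\lambda\le C_\Lambda H_S\Big(S^{-2}+\eta\log\frac2\eta\Big)\,.
\end{equation}
For either solution, let $(G_*,Y_*)$ be the value at the apex $(T_*,X_*)$. On the left side of $\Delta$ we have $G\le G_*+\delta_1$ and $Y\le Y_*+\delta_2$. On the right side, $G\ge G_*-\delta_1$ and $Y\ge Y_*-\delta_2$. Put
\[
F_1=(G-G_*-\delta_1)_+\,,\qquad F_2=(Y_*-Y-\delta_2)_+\,.
\]
Then $F_1$ vanishes on the left side and $F_2$ on the right side. By Stokes' theorem, the integral of $F_1\,dF_2$ over the base is at most $\mathcal A$ in modulus. On the base, $F_1$ is nondecreasing, while $F_2$ is nonincreasing and ends at zero. So $F_1F_2\le\mathcal A$ at each point of the base. On the rest of $\{T=0\}$ the product vanishes by monotonicity. Exchanging the roles of $G$ and $Y$ as well, we find for all $\xi\in\R$ and both signs that
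\begin{equation}\label{near}
\big(\pm(G_0(\xi)-G_*)-\delta_1\big)_+\ \big(\pm(Y_*-Y_0(\xi))-\delta_2\big)_+\le\mathcal A\,.
\end{equation}
Stokes' theorem is justified by mollifying $G$ and $Y$, after reflection in time. Mollification preserves monotonicity in $X$, and converges uniformly and in $H^1(\Delta)$.

\emph{Step 2: comparison of the two solutions.} Put $U(z)=G^1_*-G^2_*$, so that $U_\eta=Y^1_*-Y^2_*$. Then
\[
U=\int_0^{T_*}(q^2-q^1)(T,X_*,z)\,dT\,.
\]
By Definition \ref{def-weak}(c), $U$ is bounded on $\C_+$. Also $\int_I\gamma^j_\eta\,d\lambda\le1+2\sqrt h$, since this integral is an increment of $\Ree w^j$. With \eqref{speed}, it follows that $\int_{-\Lambda}^\Lambda|U_\eta|\,d\lambda$ is bounded for $\eta\le1$.

Suppose that $UU_\eta<0$ at some $z$, say $G^1_*>G^2_*$ and $Y^1_*<Y^2_*$. As $\gamma\ge\eta$, there is $\xi$ with $G_0(\xi)=\frac12(G^1_*+G^2_*)$. If $Y_0(\xi)\le\frac12(Y^1_*+Y^2_*)$, use \eqref{near} for the second solution with the upper sign. Otherwise use it for the first solution with the lower sign. In both cases $(\frac12|U|-\delta_1)_+(\frac12|U_\eta|-\delta_2)_+\le\mathcal A$. Therefore
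\[
(-UU_\eta)_+\le4\mathcal A+2\delta_1|U_\eta|+2\delta_2|U|\,.
\]
Integrate over $|\lambda|\le\Lambda$. Let $\eta\to0$, using Definition \ref{def-weak}(a) and \eqref{lateral}, and then let $S\to\infty$. This shows that $(-UU_\eta)_+\to0$ in $L^1_\loc(d\lambda)$.

Now multiply Laplace's equation for $U$ by $\chi^2U$, as in Lemma \ref{lem-flux}. We obtain
\[
\int_{\C_+}\chi^2|\nabla U|^2\le4\|U\|_{L^\infty}^2\int|\nabla\chi|^2\,,
\]
so $U$ is independent of $z$. This holds for almost every $X_*$. Differentiating in $X_*$ shows that $\gamma^1-\gamma^2$ is independent of $z$ at time $T_*$. It tends to zero as $\eta\to\infty$, so $f^1(T_*)=f^2(T_*)$. Convergence of the whole family follows from uniqueness and compactness.
\end{proof}

\section{Modulated wavetrains}\label{sec-wkb}

Corollary \ref{cor-multi} follows at once from Proposition \ref{prop-wme} and Theorem \ref{main}(iii).

\begin{proof}[Proof of Corollary \ref{cor-wkb}]
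Let $X$ be a point where $\phi_0$ has a derivative $u_0$. Then
\[
e^{-\ri\phi_0(X)/\eb}\,\Psi^\eb(0,X+\eb y)\longrightarrow\sqrt{\rho_0(X)}\,e^{\ri u_0y}\,,
\]
boundedly and locally uniformly in $y$. A constant phase does not change $\bP a$. For the limiting plane wave, $\bP a$ is the constant root of $c^2-\ri(z-u_0)c-\rho_0=0$ which vanishes at $z=\infty$. By the continuity shown in Lemma \ref{lem-weyl},
\[
w^\eb(0,X,z)\longrightarrow u_0+\sqrt{(z-u_0)^2-4\rho_0}\,.
\]
Dominated convergence gives \eqref{semicircle}, and (a) follows from Theorem \ref{main}.

For (b), note that $f(1-\theta)=0$ at $T=0$. Put $\varrho=(X^2+\lambda^2)^{1/2}$, and choose $c$ such that $|\lambda|+|V_X|\le(c-1)\varrho$ for $\varrho\ge1$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Test \eqref{renorm}, with $B(\theta)=1-\theta$, against $\Phi=\chi(e^{cT}\varrho/L)$. For large $L$, \eqref{speed} gives
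\[
\frac d{dT}\iint f(1-\theta)\Phi\ \le\ \frac CL\iint_{e^{-cT_0}L\le\varrho\le2L}\big(|J-\lambda f|-\varrho f\big)_+\ \le\ \frac C{L^3}\iint_{\varrho\le2L}h\ \le\ \frac CL\,.
\]
Letting $L\to\infty$ gives $f(1-\theta)=0$ almost everywhere, that is, $\theta\in\{0,1\}$. The last assertion follows from Lemma \ref{lem-flux} and Proposition \ref{prop-wme}.
\end{proof}

\section{Concluding remarks}\label{sec-cr}

Whitham's method closes the averaged conservation laws by assuming that the solution is locally a multiphase wave. Generalised hydrodynamics closes them by assuming local equilibrium. For the defocussing cubic NLS equation, Proposition \ref{prop-key} shows that neither assumption is needed. The Lax pair enters only through local identities, and this is why a potential of order one can be included.

The main question left open is uniqueness for \eqref{kin} when $V\neq0$. It would give convergence of the whole family in a trap. A related question is the regularity of the gap set $\{\theta=1\}$ for smooth data. Corollary \ref{cor-wkb}(b) does not exclude infinitely many gaps or a singular part of the density of states. Finally, the proof uses the cubic nonlinearity and the self-adjointness of the Zakharov--Shabat operator. It does not cover other nonlinearities or the focussing equation.

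\end{document}
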